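\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\co{\colon\thinspace}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\nrm}{\mathfrak n}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title{\bf Nonnegatively curved vector bundles\\ over lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove the converse of the soul theorem for infinitely many
$5$-manifolds. Over a $5$-dimensional lens space whose fundamental group has
order with no prime factor below $500$, the total space of every vector
bundle has a complete metric of nonnegative sectional curvature. In ranks
other than $3$ it suffices that the order be odd. The metrics are found by
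changing the soul. The method also gives results for lens spaces of all higher
dimensions.
\end{abstract}

J.~Cheeger and D.~Gromoll~\cite{CG} showed that every complete open manifold
with $\sec\ge 0$ is the total space of a vector bundle over a closed manifold
with $\sec\ge 0$, its soul. The converse problem asks, for a closed manifold
with $\sec\ge 0$, whether the total space of every vector bundle over it has a
complete metric with $\sec\ge 0$. I.~Belegradek~\cite{Bel} found that a single
total space can have infinitely many nonhomeomorphic souls. In this note we
use the freedom to choose the soul in order to solve cases of the converse
problem.

\begin{thm}\label{lens}
Let $L$ be a $5$-dimensional lens space with fundamental group of odd order
$m$. The total space of any vector bundle over $L$ of rank $\ne 3$ admits a
complete metric with $\sec\ge 0$. If all prime factors of $m$ exceed $500$,
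then this holds for every vector bundle over $L$.
\end{thm}

The converse can fail when the fundamental group of the base is
infinite~\cite{OW, BK}, while no counterexample is known when it is finite.
K.~Grove and W.~Ziller proved it for $S^4$ and $S^5$~\cite{GZ1}. As far as we
know, these were the only closed manifolds of dimension $>3$ with finite
fundamental group for which it had been established in all ranks
(cf.~\cite[Corollary 3.4]{BM}). There are partial results for
$S^7$~\cite{GZ1}, for $\CP^2$~\cite{GZ2}, and for bundles of large rank over
various bases, see e.g.~\cite{Rig, Gon, She}. We do not settle the general
problem, and even for $5$-dimensional lens spaces we leave open the case of
even $m$, and the case of rank $3$ when $m$ has a small prime factor.

The zero section in Theorem~\ref{lens} is not claimed to be a soul. In fact,
in ranks $\ge 3$ the metric of the base plays no role. Throughout, $m>1$ is
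odd, and a {\it fake lens space} is a quotient of the standard sphere
$S^{2n-1}$, $n\ge 3$, by a smooth free action of $\Z_m$; linear actions are
allowed. We write $E(\xi)$, $D(\xi)$, $S(\xi)$ for the total space, the disk
bundle and the sphere bundle of $\xi$.

\begin{thm}\label{main}
Let $\xi$ be a rank $k$ vector bundle over a $5$-dimensional fake lens space.
Suppose that $k\ge 4$, or that $k=3$ and all prime factors of $m$ exceed
$500$. Then $E(\xi)$ admits a complete metric with $\sec\ge 0$ whose soul is a
free $\Z_m$-quotient of a Brieskorn sphere
\[
W_d=\{(z_0,z_1,z_2,z_3)\in S^7\ :\ z_0^d+z_1^2+z_2^2+z_3^2=0\},
\qquad d \text{ odd}.
\]
\end{thm}

Theorem~\ref{main} implies Theorem~\ref{lens}, because bundles of rank $\le 2$
over $L$ have flat orthogonal connections. In higher dimensions the converse
problem is open for the covering sphere itself, so we consider bundles that
become trivial on it.

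\begin{thm}\label{high}
For each $n\ge 4$ there is a number $C(n)$ with the following property. Let
$B$ be a fake lens space of dimension $2n-1$ such that all prime factors of
$m$ exceed $C(n)$, and let $\xi$ be a vector bundle over $B$ of rank $k\ge 3$
whose pullback to $S^{2n-1}$ is trivial. If $k=2j+1$, assume also that the
Pontrjagin class $p_j(\xi)$ is a square in $H^*(B;\Z)$, which is automatic for
$k>n$. Then $E(\xi)$ is diffeomorphic to the total space of a flat bundle over
a linear lens space. In particular, it admits a complete metric with
$\sec\ge 0$.
\end{thm}

For example, since $\pi_6(SO(k))=0$ for $k\ge 5$, Theorem~\ref{high} covers
all bundles of rank $\ge 5$ over such $B$ in dimension $7$.

To describe the souls in Theorem~\ref{main} we need some notation. View $\Z_m$
as a subgroup of $S^1$. This gives a flat complex line bundle $\lambda$ over
any fake lens space $B$ of dimension $2n-1$, and we set $x=c_1(\lambda)$. For
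$0<j<n$ the group $H^{2j}(B;\Z)$ is cyclic of order $m$ with generator $x^j$.
Let $L(q_1,\dots,q_n)$ be the linear lens space with weights $q_i$. All
homotopy equivalences below induce the identity on $\Z_m$. Recall that $B$ is
homotopy equivalent to $L(e,1,\dots,1)$ for some unit $e$ modulo $m$, and that
$L(q_1,\dots,q_n)\simeq L(q_1\cdots q_n,1,\dots,1)$; see~\cite[\S 14E]{Wal}.

\begin{prop}\label{souls}
Let $a,b,c$ be units modulo $m$ such that $u=(b+c)/2$ is also a unit. Then
there is a fake lens space $M=M(a,b,c)$ of the form $W_d/\Z_m$ such that
\begin{enumerate}
\item[\rm (1)] $M\simeq L(abc,1,1)$;
\item[\rm (2)] $p_1(M)=(4a^2+u^2-2bc)\,x^2$;
\item[\rm (3)] if $bc$ is a square modulo $m$, then every vector bundle over
$M$ has a complete metric with $\sec\ge 0$ for which the zero section is a
soul.
\end{enumerate}
\end{prop}

The curvature in (3) comes from~\cite[Theorem E]{GZ1}: a closed cohomogeneity
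one manifold whose singular orbits have codimension two has an invariant
metric with $\sec\ge 0$. Grove and Ziller applied this to $W_d$ and its
$\Z_2$-quotients, and further nonnegatively curved cyclic quotients appear
in~\cite{DP}. Our bundles are pulled back from the equivariant bundles over
$\CP^2$ constructed in~\cite{GZ2}. The exponent $d=1$ yields only the lens
spaces with weights in arithmetic progression. Varying $d$ supplies one more
parameter, which allows us to prescribe the homotopy type and the Pontrjagin
class of the soul simultaneously.

\begin{ex}
Let $m=p$ be prime. The proof of Proposition~\ref{souls} shows that there are
$2p$ bundles of rank $3$ over a $5$-dimensional lens space. The flat ones are
the sums $\lambda^q\oplus\R$, and they account for only $(p+1)/2$ of these. By
Theorem~\ref{lens}, all $2p$ total spaces have $\sec\ge 0$ once $p>500$.
\end{ex}

The soul is changed by means of surgery on disk bundles. Surgery was used in a
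similar way in~\cite{BKS} to sharpen the examples of nonhomeomorphic souls
in~\cite{Bel, KPT}. We refer to~\cite{Wal, MM} for the following facts. A
homotopy equivalence $f\co M\to B$ of closed smooth manifolds has a normal
invariant $\nrm(f)\in[B,G/O]$, whose image in $[B,BO]$ is, up to sign, the
difference of the tangent bundles. A fiber homotopy equivalence
$\phi\co S(\zeta)\to S(\xi)$ over $B$ extends radially to a homotopy
equivalence of disk bundle pairs, with normal invariant
$\nrm(\phi)\in[B,G/O]$. Up to a universal sign, $\nrm(\phi)$ is the virtual
bundle $\xi-\zeta$ together with the stable fiber homotopy trivialization
given by $\phi$. In this form it makes sense over any finite complex and
commutes with pullbacks. We give $[B,G/O]$ the Whitney sum group structure.

\begin{lem}\label{surgery}
Let $\dim B\ge 5$, and let $\zeta$, $\xi$ have rank $\ge 3$. If
$\nrm(f)+\nrm(\phi)=0$, then $E(\xi)$ is diffeomorphic to $E(f^*\zeta)$.
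\end{lem}

\begin{proof}
Put $D=D(\xi)$ and $D'=D(f^*\zeta)$. By the composition formula, the homotopy
equivalence of pairs $D'\to D(\zeta)\to D$ has normal invariant
$\nrm(f)+\nrm(\phi)=0$. Since $\pi_1(\partial D)\cong\pi_1(D)$, Wall's
$\pi$--$\pi$ theorem~\cite[Theorem 3.3 and \S 17D]{Wal} gives an
$h$-cobordism of pairs $(V,C)$ from $(D,\partial D)$ to $(D',\partial D')$.

Regard $V$ as an $h$-cobordism rel boundary from $D\cup C$ to $D'$. Write its
side, which is a product, as $C_1\cup C_2$, where $C_1$, $C_2$ are mutually
inverse $h$-cobordisms. Then $V$ is also an $h$-cobordism rel boundary from
$D\cup C\cup C_1$ to $D'\cup C_2$. The torsion of $C_1$ is arbitrary, and all
the fundamental groups agree, so we can make the torsion of this last
$h$-cobordism vanish. By the $s$-cobordism theorem $D\cup C\cup C_1$ is
diffeomorphic to $D'\cup C_2$. An $h$-cobordism of dimension $\ge 6$ with one
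end deleted is a half-open collar, so the interiors of these two manifolds are
$E(\xi)$ and $E(f^*\zeta)$.
\end{proof}

We classify bundles, spherical fibrations and normal invariants with the help
of one observation.

\begin{lem}\label{maps}
Let $B$ be a fake lens space of dimension $2n-1$. Let $\kappa\co Y\to K$ be a
map from a simply connected space to a finite product of spaces $K(\Z,i)$ with
$i\ge 4$. Suppose that the homotopy groups of its homotopy fiber $\Phi$ are
finite of order prime to $m$ in degrees $\le 2n-1$. If two maps $B\to Y$ have
homotopic compositions with $\kappa$, and homotopic pullbacks to $S^{2n-1}$,
then they are homotopic.
\end{lem}

\begin{proof}
We may assume that $\kappa$ is a fibration and that the two maps lift the same
map to $K$. The obstructions to a vertical homotopy lie in the groups
$H^i(B;\pi_i\Phi)$, with untwisted coefficients, which vanish for $0<i<2n-1$.
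So we may assume that the maps differ only on the top cell, by an element
$\delta\in\pi_{2n-1}(Y)$ of finite order prime to $m$. Their pullbacks to
$S^{2n-1}$ differ by $m\delta$, and therefore $\delta=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{souls}]
Choose an odd positive integer $d$ with $da\equiv u \pmod m$, and put
$h=(b-c)/2$. Thus $b=u+h$ and $c=u-h$ modulo $m$. Write the points of $W_d$ as
$(z_0,z)$ with $z\in\C^3$, and note that $z\ne 0$. The manifold $W_d$ is
diffeomorphic to $S^5$, and the group $\Gamma=S^1\times SO(3)$ acts on it by
\[
(t,A)\cdot(z_0,z)=(t^2z_0,\ t^dAz).
\]
This action has cohomogeneity one, and both singular orbits have codimension
two~\cite[Section 2]{GZ1}. Identify $S^1$ with $SO(2)\subset SO(3)$, and embed
$\Z_m$ in $\Gamma$ by $t\mapsto(t^a,t^h)$. The weights of $\Z_m$ on $\C^4$ are
$2a,u,b,c$. They are units, so the action on $S^7$ is free. Let $M=W_d/\Z_m$.

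First we prove (1) and (2). Consider the map $W_d\to S^5$,
$(z_0,z)\mapsto z/|z|$. Over the points with $z_1^2+z_2^2+z_3^2\ne 0$ it is a
$d$-fold covering, whose sheets are permuted transitively by the subgroup
$\Z_d\subset S^1$ of the connected group $\Gamma$. Hence it has degree
$\pm d$, and so does the induced map $M\to L(u,b,c)$. Choose $d'>0$ with
$dd'\equiv 1\pmod m$. Raising the first coordinate to the power $d'$ and
normalizing defines a map $L(u,b,c)\to L(a,b,c)$ of degree $d'$. The composite
has degree $\pm1$ modulo $m$. Altering it on a disk by a multiple of the
covering $S^5\to L(a,b,c)$ makes the degree $\pm1$. The resulting map induces
an isomorphism on $\pi_1$ and a homotopy equivalence of universal covers,
which proves (1).

The polynomial defining $W_d$ has weight $2u$ under $\Z_m$, so the normal
bundle of $M$ in $S^7/\Z_m$ is $\lambda^{2u}$. Thus
\[
TM\oplus\lambda^{2u}\oplus\R\cong
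\lambda^{2a}\oplus\lambda^{u}\oplus\lambda^{b}\oplus\lambda^{c},
\]
and $p_1(M)=(4a^2-3u^2+b^2+c^2)x^2$. This is (2), because $b^2+c^2=4u^2-2bc$.

Second, we construct rank $3$ bundles over $M$. The standard action of $SO(3)$
on $\CP^2$ has cohomogeneity one. Its singular isotropy groups are the group
$K_-\cong SO(2)$ of rotations about $e_3$, at the point $[1:i:0]$, and the
stabilizer $K_+\cong O(2)$ of the line $\R e_1$, at the point $[1:0:0]$. The
principal isotropy group $H$ is generated by $\mathrm{diag}(-1,-1,1)$;
see~\cite[Section 2]{GZ2}. Let $r$ be an odd integer and $s$ any integer.
Define homomorphisms $K_\pm\to SO(3)$ that are the identity on $H$, by
multiplying the angles of rotations about $e_3$ by $r$, and the angles of
rotations about $e_1$ by $s$, respectively. The bundles
$SO(3)\times_{K_\pm}(D^2\times\R^3)$ glue to an $SO(3)$-equivariant oriented
Euclidean bundle $V_{r,s}$ over $\CP^2$.

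With coefficients in $\Z[1/2]$, the Mayer--Vietoris sequence gives
\[
H^4_{SO(3)}(\CP^2)=H^4(BK_-)\oplus H^4(BK_+).
\]
Let $(y_-,y_+)$ be the equivariant class $p_1(\R^3)$ of the standard
representation. Then $p_1(V_{r,s})=(r^2y_-,s^2y_+)$. On the fibers of the
tautological line bundle $\gamma$ at the two points above, $K_-$ acts with
weight $\pm1$, and $K_+$ acts through $\{\pm1\}$. Hence
$c_1(\gamma)^2=(y_-,0)$, and
\begin{equation}\label{p1}
p_1(V_{r,s})=(r^2-s^2)\,c_1(\gamma)^2+s^2\,p_1(\R^3).
\end{equation}

The map $\pi\co W_d\to\CP^2$, $(z_0,z)\mapsto[z]$, is equivariant with respect
to the projection $\Gamma\to SO(3)$. Therefore $\pi^*V_{r,s}$ is
$\Gamma$-equivariant and descends to a bundle $\eta_{r,s}$ over $M$. In the
same way $\R^3$ descends to $\lambda^h\oplus\R$, and the nowhere zero section
$z$ of $\pi^*\gamma$ shows that $\gamma$ descends to $\lambda^{-u}$. Since
$u^2-h^2=bc$, formula~\eqref{p1} yields
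\begin{equation}\label{p1M}
p_1(\eta_{r,s})=(r^2u^2-s^2bc)\,x^2.
\end{equation}

Third, we show that $\pi^*V_{r,s}$ is trivial if $s$ is odd, and nontrivial if
$s\equiv 2\pmod 4$. The map $\pi$ is a map $W_d\to S^5$ of odd degree followed
by the Hopf map, and $\pi_4(SO(3))=\Z_2$. So $\pi^*V_{r,s}$ is trivial exactly
when $V_{r,s}$ extends over $\CP^3$. Let $y$ generate $H^2(\CP^3;\Z)$, and
recall that $Sq^2(y^2)=0$ modulo $2$. Forgetting the action in~\eqref{p1}
gives $p_1(V_{r,s})=(r^2-s^2)y^2$.

If $s$ is odd, then $p_1$ is even, so $w_2=0$ and $V_{r,s}$ is pulled back
from $\CP^2/\CP^1=S^4$. The attaching map $S^5\to S^4$ of the top cell of
$\CP^3/\CP^1$ is nullhomotopic because $Sq^2(y^2)=0$, so $V_{r,s}$ extends. If
$s\equiv2\pmod 4$, then $r^2-s^2\equiv 5\pmod 8$. An extension over $\CP^3$
would lift to a $U(2)$-bundle with $c_1^2-4c_2=(r^2-s^2)y^2$, and then $c_1$
and $c_2$ would both be odd. This contradicts Wu's formula
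$Sq^2c_2=c_1c_2$ modulo $2$.

Next, suppose that $bc=w^2$ modulo $m$. We claim that every rank $3$ bundle
over $M$ is one of the $\eta_{r,s}$. As $m$ is odd, all vector bundles over
$M$ are spin. Lemma~\ref{maps}, applied to $c_2\co BS^3\to K(\Z,4)$, shows
that a rank $3$ bundle is determined by $p_1=-4c_2$ together with its pullback
to $W_d$. The coefficient $(ru-sw)(ru+sw)$ in~\eqref{p1M} takes every value
modulo $m$, since $2$, $u$, $w$ are units. The residues of $r$, $s$ modulo $4$
can be chosen independently of their residues modulo $m$, so by the third step
each value occurs with either pullback. This proves the claim.

Finally, we prove (3). Bundles of rank $\le2$ are flat. A bundle of rank
$k\ge 3$ is associated with a principal $S^3\times S^3$-bundle $Q\to M$. This
is clear for $k=3,4$. For $k\ge 5$ the structure group even reduces to
$Sp(1)\subset Sp(2)=\mathrm{Spin}(5)$, because $\mathrm{Spin}(k)/Sp(1)$ is
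$4$-connected. By the claim, the quotient of $Q$ by the center of
$S^3\times S^3$ has the form $P/\Z_m$, where $P\to W_d$ is the fiber product
of the oriented frame bundles of $\pi^*V_{r,s}$ and $\pi^*V_{r',s'}$ for some
$r,s,r',s'$.

The orbits of $\Gamma\times SO(3)\times SO(3)$ on $P$ are the preimages of the
$\Gamma$-orbits on $W_d$. So this action has cohomogeneity one and singular
orbits of codimension two, and by~\cite[Theorem E]{GZ1} it preserves a metric
with $\sec\ge0$. The metric descends to $P/\Z_m$, and then lifts to an
$S^3\times S^3$-invariant metric on the finite cover $Q$. The quotient metric
on $Q\times_{S^3\times S^3}\R^k$, with $\R^k$ flat, is complete, has
$\sec\ge0$ by O'Neill's formula, and has the zero section as a soul.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $B\simeq L(e,1,1)$ be the base of $\xi$. By Lemma~\ref{surgery} and
Proposition~\ref{souls}, it suffices to find a homotopy equivalence
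$f\co M(a,b,c)\to B$ with $bc$ a square, and a fiber homotopy equivalence
$\phi\co S(\zeta)\to S(\xi)$, such that $\nrm(f)+\nrm(\phi)=0$.

The groups $\pi_i(G/O)$ for $1\le i\le5$ are $0,\Z_2,0,\Z,0$, and the bundle
underlying a generator of $\pi_4(G/O)$ has $p_1=\pm48$. Since $m$ is odd, it
follows that
\[
[B,G/O]\cong H^4(B;\Z)\cong\Z_m,
\]
and that $p_1\co[B,G/O]\to H^4(B;\Z)$ is multiplication by $\pm48$.

First, let $k\ge4$. Take any homotopy equivalence $f\co M(e,1,1)\to B$. We
show that every element of $[B,G/O]$ has the form $\nrm(\phi)$. Let $\theta$
be the rank $k$ bundle over $S^4$ whose clutching map is $12$ times a
generator of $\pi_3(SO(3))$. It has $p_1=\pm48$. As in~\cite{Bel}, it has a
fiber homotopy trivialization $\phi_0$, because for $k\ge 4$ the class of its
spherical fibration factors through the $J$-homomorphism
$\pi_3(SO(3))\to\pi_6(S^3)=\Z_{12}$. Thus $\nrm(\phi_0)$ generates
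$\pi_4(G/O)$. We take $\phi_0$ to be the identity over the base point.

Replace $B$ by a homotopy equivalent complex with one cell in each dimension
$\le5$, and let $X$ be its quotient by the $2$-skeleton. As $\xi$ is spin, it
is the pullback of a bundle $\xi_0$ over $X$. Since $\dim B=5$, any class
$\alpha\in H^4(B;\Z)$ is the pullback of the generator under some map
$B\to S^4$. The cells of $X\times S^4$ outside $X\vee S^4$ have dimension
$\ge7$, so the resulting map $B\to X\times S^4$ deforms to a map
$\rho\co B\to X\vee S^4$. Then $\rho^*(\xi_0\vee\R^k)\cong\xi$. Put
\[
\zeta=\rho^*(\xi_0\vee\theta),\qquad\phi=\rho^*(\mathrm{id}\vee\phi_0).
\]
The class $\nrm(\mathrm{id}\vee\phi_0)$ is trivial on $X$ and is a generator
on $S^4$. Hence $\nrm(\phi)=\pm\alpha$, with a sign independent of $\alpha$,
as required.

Now let $k=3$, and write $p_1(B)=Nx^2$. We take $\zeta=\xi$ and
$\phi=\mathrm{id}$. Since $m$ is prime to $48$, the normal invariant of $f$
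vanishes as soon as $f$ preserves $p_1$. By Proposition~\ref{souls} it remains
to solve
\begin{equation}\label{system}
abc=e,\qquad 4a^2+u^2-2bc=N,\qquad b+c=2u,\qquad bc=w^2
\end{equation}
in units $a,b,c,u,w$ modulo $m$. Consider the polynomials
\[
F_1(w)=2w^6+Nw^4-4e^2,\qquad F_2(w)=w^6+Nw^4-4e^2 .
\]
Suppose that $w$ is a unit for which $F_1(w)$ and $F_2(w)$ are squares of
units. Choose units $u$, $h$ with $u^2=F_1(w)/w^4$ and $h^2=F_2(w)/w^4$. Then
$u^2-h^2=w^2$, and
\[
a=e/w^2,\qquad b=u+h,\qquad c=u-h
\]
solve~\eqref{system}. A unit modulo the odd number $m$ is a square if it is a
square modulo each prime factor. So it is enough to find $w$ in the field
$\mathbb F_p$ for each prime $p$ dividing $m$.

Each $F_i$ is a cubic in $w^2$ with nonzero constant term, so it has a root of
odd multiplicity in $\overline{\mathbb F}_p$. Since $F_1-F_2=w^6$, the two
polynomials have no common root. Hence none of $F_1$, $F_2$, $F_1F_2$ is a
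constant multiple of a square. For such a polynomial $F$ and the quadratic
character $\chi$, Weil's bound~\cite[Theorem 5.41]{LN} says that
$|\sum_w\chi(F(w))|\le(\deg F-1)\sqrt p$. Therefore, for $p>500$,
\[
\sum_{w\in\mathbb F_p}\bigl(1+\chi(F_1(w))\bigr)\bigl(1+\chi(F_2(w))\bigr)
\ \ge\ p-21\sqrt p\ >\ 28 .
\]
The term $w=0$ is at most $4$, and each of the at most $12$ roots of $F_1F_2$
contributes at most $2$. So some other term is positive, which gives the
required $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{high}]
If $k>2n$, then $\xi$ is the sum of a trivial bundle and a bundle of rank
$2n$. The pullback of the latter to $S^{2n-1}$ is stably trivial, hence
trivial. So we may assume that $k\le 2n$, and then we may let $C(n)$ depend on
$k$. Orient $\xi$, put $j=\lfloor k/2\rfloor$ and $l=\lfloor(n-1)/2\rfloor$,
and let $B\simeq L(e,1,\dots,1)$.

First, we find a flat bundle that is fiber homotopy equivalent to $\xi$.
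Choose $q$ such that $\xi$ has Euler class $qx^j$ if $k$ is even, and
$p_j(\xi)=(qx^j)^2$ if $k$ is odd. The flat bundle
\[
\zeta=\lambda^q\oplus\lambda^{\oplus(j-1)}\oplus\R^{k-2j}
\]
has the same Euler class, respectively the same $p_j$, as $\xi$.

Let $SG_k$ be the monoid of degree one self-maps of $S^{k-1}$. The space
$BSG_k$ is simply connected with finitely generated homotopy groups. For even
$k$ it is rationally $K(\mathbb Q,k)$, by means of the Euler class. For odd
$k$ it is rationally $K(\mathbb Q,4j)$, by means of a class that restricts to
$p_j$ on $BSO(k)$. Indeed, the total space of an oriented $S^{2j}$-fibration
$\pi$ has a unique rational class $v$ of degree $2j$ with $\pi_!v=2$ and
$\pi_!v^2=0$. For a linear sphere bundle $v$ is the vertical Euler class, and
$\frac12\pi_!v^3=p_j$. Let $\kappa$ be the Euler class if $k$ is even, and an
integral lift of a nonzero multiple of $\frac12\pi_!v^3$ if $k$ is odd. All
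torsion in $H^*(BSO(k);\Z)$ has order two, so $\kappa(\zeta)=\kappa(\xi)$. For
large $C(n)$, Lemma~\ref{maps} applies to $\kappa$ and gives an oriented fiber
homotopy equivalence $\phi\co S(\zeta)\to S(\xi)$.

Second, we show that for large $C(n)$ and arbitrary $N_1,\dots,N_l$ the system
\begin{equation}\label{weights}
\sum_{i=1}^n q_i^{2s}=N_s\quad(1\le s\le l),\qquad q_1\cdots q_n=e
\end{equation}
is solvable modulo $m$. By Hensel's lemma and the Chinese remainder theorem,
it suffices to find, for every prime $p>C(n)$, a solution over $\mathbb F_p$
at which the Jacobian has rank $l+1$. Assume $p>n$. A Vandermonde determinant
gives the following fact over $\overline{\mathbb F}_p$:
\begin{quote}
$(*)$ if $\sum_i q_i^{2s}=0$ for $1\le s\le l$ and some $q_i\ne 0$, then the
$q_i^2$ take more than $l$ distinct nonzero values.
\end{quote}
Homogenize~\eqref{weights} with a variable $q_0$ to get a subscheme
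$Z\subset\mathbb P^n$. Its components have dimension at least
$D=n-l-1\ge 2$. We claim that the Jacobian drops rank only on a subset of $Z$
of dimension $\le D-2$.

At a point with $q_0=1$ all $q_i$ are nonzero. After rescaling its rows and
columns, the Jacobian becomes the matrix $(q_i^{2s})_{0\le s\le l}$. This has
full rank unless the $q_i^2$ take at most $l$ values. There are only finitely
many such points, in number bounded in terms of $n$. Indeed, for each of the
finitely many patterns of equalities among the $q_i^2$, the power sums are
homogeneous polynomials in at most $l$ variables, with no nontrivial common
zero by $(*)$, so they define a finite map of bounded degree.

At a point with $q_0=0$, fact $(*)$ shows that the differentials of the power
sums are independent, even as functions of the nonzero coordinates alone. At
least one $q_i$ with $i\ge1$ vanishes. If exactly one does, then the
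differential of the last equation is a nonzero multiple of $dq_i$, so the
Jacobian has full rank, and $Z$ is transverse to the hyperplane $q_0=0$. The
points where two given coordinates $q_i$, $i\ge 1$, vanish form a subset of
codimension $l$ in $\mathbb P^{n-3}$, that is, of dimension $D-2$. This proves
the claim.

Thus $Z$ is a complete intersection of dimension $D$ that is smooth in
codimension one. Over $\overline{\mathbb F}_p$ it is connected, and it is
normal by Serre's criterion, so it is irreducible. By the Lang--Weil
theorem~\cite{LW} it has $p^D+O(p^{D-1/2})$ points over $\mathbb F_p$, where
the implied constant depends only on $n$. Only $O(p^{D-1})$ of them are
singular or satisfy $q_0=0$. Hence~\eqref{weights} is solvable.

Third, we choose the new base. The total Pontrjagin class of
$L=L(q_1,\dots,q_n)$ is $\prod_i(1+q_i^2x^2)$. By Newton's formulas, the second
step allows us to prescribe its components of degrees $4,\dots,4l$
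arbitrarily while keeping $q_1\cdots q_n=e$. The higher components vanish for
dimensional reasons. So there are a linear lens space $L$ and a homotopy
equivalence $f\co L\to B$ with
\[
p(TL\oplus f^*\zeta)=f^*p(TB\oplus\xi).
\]
This says that the stable bundle underlying $\nu=\nrm(f)+\nrm(\phi)$ has
trivial Pontrjagin classes.

Finally, we arrange that $\nu=0$. The homotopy groups of $G/O$ are finitely
generated, and $G/O\to BSO$ is a rational equivalence. For large $C(n)$,
Lemma~\ref{maps} therefore applies to
\[
(p_1,\dots,p_l)\co G/O\to\prod_{s=1}^{l}K(\Z,4s),
\]
and $\pi_{2n-1}(G/O)$ is finite of order prime to $m$. So it is enough to make
the pullback $\tilde\nu$ of $\nu$ to $S^{2n-1}$ vanish. The lift of $f$ is a
homotopy equivalence of standard spheres, so it has trivial normal invariant.
The pullbacks of $\zeta$ and $\xi$ are trivial, so the lift of $\phi$ is given
by an element $\beta\in\pi_{2n-1}(SG_k)$. Thus $\tilde\nu=\iota(\beta)$, where
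$\iota\co\pi_{2n-1}(SG_k)\to\pi_{2n-1}(G/O)$ is, up to sign, the natural
homomorphism. Altering $\phi$ over a disk in $B$ by $t\beta$, $t\in\Z$,
replaces $\tilde\nu$ by $(1+tm)\iota(\beta)$ and leaves the Pontrjagin classes
unchanged. For a suitable $t$ this class is zero. Then $\nu=0$, and by
Lemma~\ref{surgery} the manifold $E(\xi)$ is diffeomorphic to $E(f^*\zeta)$,
which is a free isometric quotient of the Riemannian product
$S^{2n-1}\times\R^k$.
\end{proof}

\end{document}
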